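\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Planar functions satisfy equations of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{51E15, 11T06, 11G25, 11T23}

\begin{abstract}
Dembowski and Ostrom asked whether every planar function on $\F_{p^n}$ is quadratic when viewed as a map $\F_p^n\to\F_p^n$. We show that the graph of every planar function lies on an $n$-dimensional algebraic set whose degree is bounded in terms of $n$ alone. Nothing is assumed about the shape of the function. It follows that for each $n$ the number of planar functions on $\F_{p^n}$ is bounded by a polynomial in $p$. The proof rests on a new structure theorem for arbitrary subsets of $\F_p^N$.
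\end{abstract}

\maketitle


\section{Introduction}

Let $p$ be an odd prime and put $q=p^n$. A map $f\colon\F_q\to\F_q$ is \emph{planar} if $x\mapsto f(x+h)-f(x)$ permutes $\F_q$ for each $h\ne 0$. Only the additive group enters this definition, so we identify $\F_q$ with $\F_p^n$. Dembowski and Ostrom \cite{DO} introduced these maps in order to build projective planes, and they have since been used for relative difference sets, codes and block ciphers. Zhou \cite{Zhou} found a counterpart in characteristic $2$.

The central problem is to determine all planar functions. As Scherr and Zieve stress in \cite{ScZ}, in every characteristic except $3$ all known examples are quadratic, meaning that their coordinates are polynomials of degree at most $2$ on $\F_p^n$. The Dembowski--Ostrom conjecture says that there are no others when $p\ge 5$. For $p=3$ there are the non-quadratic monomials of Coulter and Matthews \cite{CM}. The conjecture was proved for $n=1$ by Gluck \cite{Gl}, Hiramine \cite{Hi}, and R\'onyai and Sz\H{o}nyi \cite{RS}.

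For $n>1$, the classification results in the literature concern functions of a prescribed shape. Monomials have been classified for $n=2,3,4$ \cite{Co,BCV,CL}, for $n$ a power of $2$ and $p>5$ \cite{BB}, and for degree at most $q^{1/4}$ \cite{Zi}. See \cite{SZ,ScZ,MZ} for monomials in characteristic $2$. Quadratic planar functions correspond to commutative semifields, of which new families continue to appear \cite{GK}. The closest earlier result on \emph{arbitrary} planar functions is the bound of Beierle and Beyne \cite{BB}, which implies that the coordinates have degree at most $1+n(p-1)/2$. For $n\ge 2$ this leaves exponentially many candidates in $p$. We show that a planar function is an algebraic function whose degree is bounded independently of $p$.

\begin{thm} \label{main}
For each positive integer $n$ there is a constant $C$ with the following property. If $p$ is an odd prime and $f\colon\F_p^n\to\F_p^n$ is planar, then the graph of $f$ lies in an algebraic subset of $\A^{2n}$ which has dimension at most $n$ and is defined by polynomials over\/ $\F_p$ of degree at most $C$.
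\end{thm}

In particular, each coordinate $f_i$ satisfies an identity $G(x,f_i(x))=0$ in which $G$ is a nonzero polynomial of bounded degree. The conjecture predicts that there are only polynomially many planar functions in each dimension, and we confirm this prediction.

\begin{thm} \label{count}
For each positive integer $n$ there is a constant $C$ such that, for every odd prime $p$,
\begin{enumerate}
\item any two distinct planar functions on $\F_{p^n}$ differ in at least $p^n/C$ places, and
\item there are at most $p^C$ planar functions on $\F_{p^n}$.
\end{enumerate}
\end{thm}

Thus the number of planes of order $p^n$ which come from planar functions is polynomial in $p$. By contrast, the number of translation planes of order $p^2$ is exponential in $p$.

Both theorems are deduced from the following result, which has nothing to do with planarity. For a set $A\subseteq\F_p^N$ and a polynomial $\Psi$, write $A_\Psi:=\{P\in A:\Psi(P)\ne 0\}$. Throughout, ``irreducible'' means irreducible over the algebraic closure.

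\begin{thm} \label{isolate}
For each positive integer $N$ and each $\epsilon>0$ there is a constant $C$ with the following property. For every prime $p$ and every nonempty $A\subseteq\F_p^N$, there are a polynomial $\Psi$ over\/ $\F_p$ of degree at most $\epsilon p$, and an irreducible variety $Y\subseteq\A^N$ over\/ $\F_p$ of degree at most $C$, such that
\[
A_\Psi\subseteq Y\qquad\text{and}\qquad |A_\Psi|\ge p^{\dim Y}/C.
\]
\end{thm}

For a typical small set $A$, the variety $Y$ will be a point. But the Fourier transform of a planar graph is divisible by $p^{n/2}$, and multiplying by a polynomial of degree $\epsilon p$ costs very little of this divisibility. We will show that a function on a suitably curved $k$-dimensional variety cannot have Fourier transform divisible by much more than $p^{k/2}$. This forces $\dim Y=n$.

Several of the ingredients are borrowed. Stickelberger's theorem was applied to general planar functions in \cite{BB}. The auxiliary polynomials in Sections~\ref{secisolate} and~\ref{secmain} are in the tradition of Stepanov \cite{St} and St\"ohr--Voloch \cite{SV}. The estimates for Hilbert functions are due to Chardin and Philippon \cite{Ch,CP}, and the use of low-degree polynomials to find structure in a point set goes back to Guth and Katz \cite{GuK}.

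We do not prove the Dembowski--Ostrom conjecture. Our results have content only when $p$ is large compared to $n$, and even then we do not show that the algebraic functions in Theorem~\ref{main} are quadratic. We comment on this in Section~\ref{secremarks}, after proving Theorems~\ref{isolate}, \ref{main} and~\ref{count} in the next three sections.


\section{Proof of Theorem~\ref{isolate}} \label{secisolate}

We begin with conventions which apply in all three proofs. Each theorem is trivial when $p$ is bounded, so we may consider a sequence of putative counterexamples with $p\to\infty$. Fix a nonprincipal ultrafilter on the index set. Every object depends on the index, and every assertion is meant to hold on a set belonging to the ultrafilter. The symbols $O$, $o$ and $\gg$ are taken along the ultrafilter, and a \emph{fixed} quantity is one which does not depend on the index.

The ultraproduct $L$ of the fields $\F_p$ has characteristic $0$. An algebraic set over $L$ is the same thing as a sequence of algebraic sets over $\F_p$ defined by polynomials of bounded degree. We call such a sequence \emph{bounded}. Its members have the same dimension, Hilbert function, and irreducibility and smoothness properties as the set over $L$, and the Lang--Weil estimates apply to them. Finally, if a property of an integer $j$ passes to smaller integers and holds for every $j=o(p)$, then it holds for $j\le\delta p$ with some fixed $\delta>0$, since the least $j$ for which it fails is not $o(p)$.

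For a set or scheme $Z\subseteq\A^N$, let $h_Z(j)$ be the dimension of the space of restrictions to $Z$ of polynomials of degree at most $j$. We use the same notation for ideals. The next lemma collects standard facts; for (a) and (b) see \cite{Ch,CP}.

\begin{lemma} \label{tools}
We work in $\A^N$ over\/ $\overline{\F}_p$. Let $Z$ be an irreducible variety of dimension $k$.
\begin{enumerate}
\item[(a)] We have $h_Z(j)\le (j+1)^k\deg Z$.
\item[(b)] Let $I$ be generated by polynomials of degree at most $d$. Let $\fa\supseteq I$ be an intersection of primary ideals whose radicals are $k$-dimensional minimal primes of $I$. Then $h_{\fa}(j)\ge\binom{j-Nd+k}{k}\deg\fa$ for $j\ge Nd$.
\item[(c)] Let $g_1,\dots,g_c$ have degree at most $d$, and let $P$ be a common zero at which their differentials are independent. Suppose that $Z$ is the component of $V(g_1,\dots,g_c)$ through $P$. Then some polynomial of degree at most $cd$ vanishes on $V(g_1,\dots,g_c)\setminus Z$ but not at $P$.
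\item[(d)] Let $\Phi$ have degree at most $j$ and not vanish on $Z$. Then the orders of vanishing of $\Phi|_Z$ at the smooth\/ $\F_p$-points of $Z$ add up to at most $jp^{k-1}\deg Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
By B\'ezout's theorem, a polynomial of degree at most $j$ which vanishes on $j+1$ general parallel hyperplane sections of $Z$ must vanish on $Z$. This gives (a) by induction on $k$.

For (b) and (c), put $c=N-k$ and take general linear coordinates $u_1,\dots,u_k,w_1,\dots,w_c$. In (b), let $g_1,\dots,g_c$ be general linear combinations of the generators of $I$. Write
\[
g_i(u,w)-g_i(u,w')=\sum_l g_{il}(u,w,w')\,(w_l-w'_l),
\]
and let $\Delta:=\det(g_{il})$ be the Bezoutian, which has degree at most $cd$.

In (b), let $B$ be the product of the local rings of $\overline{\F}_p(u)[w]/(g_1,\dots,g_c)$ at the primes in question. This is a finite complete intersection over $\overline{\F}_p(u)$, so the image of $\Delta$ in $B\otimes B$ is $\sum e_i\otimes e_i^*$ for a pair of dual bases \cite{SS}. Hence $B$ is spanned by monomials in $w$ of degree at most $cd$. So is its quotient by $\fa$, which has dimension $\deg\fa$. Multiplying a monomial basis of this quotient by monomials in $u$ proves (b).

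In (c), let $\Psi(u,w)$ be the sum of $\Delta(u,w,w')$ over the points $(u,w')\in Z$, counted with multiplicity. This is a trace from $Z$ to $\A^k$, so it is a polynomial of degree at most $cd$. If $(u,w)$ and $(u,w')$ are common zeros of the $g_i$, then $\Delta$ is $0$ when $w\ne w'$ and is $\det(\partial g/\partial w)$ when $w=w'$. Thus $\Psi$ has the required properties.

For (d), the divisor of $\Phi$ is an effective cycle of dimension $k-1$ and degree at most $j\deg Z$. It suffices to show that the multiplicities of an irreducible $l$-dimensional variety $W$ at the $\F_p$-points add up to at most $p^l\deg W$. This follows by induction on $l$, on intersecting $W$ with the $p$ rational level sets of a coordinate which is nonconstant on $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{isolate}]
We must find $\Psi$ of degree $o(p)$ and a bounded irreducible variety $Y$ with $A_\Psi\subseteq Y$ and $|A_\Psi|\gg p^{\dim Y}$.

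Let $c\ge 0$ be maximal such that there are polynomials $\Psi,g_1,\dots,g_c$ over $\F_p$ of degree $o(p)$ for which the $g_i$ vanish on $A_\Psi$ and have independent differentials at some point $P\in A_\Psi$. Let $Z$ be the component of $V(g_1,\dots,g_c)$ through $P$. It is defined over $\F_p$ and has dimension $k:=N-c$. Name the coordinates $u_1,\dots,u_k,w_1,\dots,w_c$ so that $J:=\det(\partial g/\partial w)$ is nonzero at $P$.

By Lemma~\ref{tools}(c), some polynomial of degree $o(p)$ vanishes on $A_\Psi\setminus Z$ but not at $P$. We may take it over $\F_p$, by expanding its coefficients in an $\F_p$-basis. Multiply $\Psi$ by this polynomial and by $J$, and then replace $A$ by $A_\Psi$. Now $P\in A\subseteq Z$, and $J$ has no zeros on $A$. We will show that $Y=Z$ works. This is clear if $k=0$, so assume $k\ge 1$.

Let $d=o(p)$ be a positive upper bound for the degrees of the $g_i$. The derivations
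\[
\xi_i(\Phi):=\det\frac{\partial(\Phi,g_1,\dots,g_c)}{\partial(u_i,w_1,\dots,w_c)}\qquad(1\le i\le k)
\]
raise degrees by at most $Nd$, and act on $Z$ as $J\,\partial/\partial u_i$. Write $\xi^\alpha:=\xi_1^{\alpha_1}\cdots\xi_k^{\alpha_k}$. For fixed $M$, a function on $Z$ vanishes to order at least $M$ at a point with $J\ne 0$ if and only if it is killed there by every $\xi^\alpha$ with $|\alpha|<M$. The maximality of $c$ implies that
\begin{equation} \label{stable}
\text{if $\Phi$ has degree $o(p)$ and vanishes on $A$, then so does each $\xi_i\Phi$.}
\end{equation}

\emph{Step 1: every polynomial of degree $o(p)$ which vanishes on $A$ vanishes on $Z$.}
Suppose that $\Phi$ is a counterexample. Choose an integer $d_0=o(p)$ with $d_0\ge\deg\Phi$ and $d=o(d_0)$, and put $d_i:=(4N)^id_0$ and $H:=h_A(d_N)$. Let $I_i$ be the ideal generated by the polynomials of degree at most $d_i$ which vanish on $A$. The components of $V(I_i)$ which meet $A$ are proper subvarieties of $Z$. Let $e_{i,l}$ be the total degree of those of dimension $l$, and let $e'_{i,l}$ be the contribution to $e_{i,l}$ from the components which are contained in $V(I_{i+1})$.

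Fix $M$, let $i<N$, and let $W$ be a component counted by $e'_{i,l}$. Suppose that $\Phi'$ has degree at most $d_{i+1}/2$ and vanishes on $A$. By \eqref{stable} we have $\xi^\alpha\Phi'\in I_{i+1}$ for $|\alpha|<M$. Since $J$ does not vanish identically on $W$, it follows that $\Phi'|_Z$ vanishes to order at least $M$ along $W$. The polynomials with this property form a primary ideal which contains $I_i$ and has degree at least $M\deg W$. Intersecting these ideals over all such $W$, and applying Lemma~\ref{tools}(b), gives
\[
H\ge h_A(d_{i+1}/2)\ge M e'_{i,l}\binom{Nd_i+l}{l}.
\]
As $M$ is arbitrary, we get $e'_{i,l}d_0^l=o(H)$.

A component of $V(I_{i+1})$ which meets $A$ is either a component of $V(I_i)$ or lies in one of larger dimension. So B\'ezout's theorem gives
\[
e_{i+1,l}\,d_0^l\le e'_{i,l}\,d_0^l+O\Bigl(\sum_{l'>l}e_{i,l'}\,d_0^{l'}\Bigr).
\]
By descending induction on $l$, we have $e_{i,l}d_0^l=o(H)$ whenever $k-l\le i\le N$. But the components of $V(I_N)$ which meet $A$ cover $A$, so Lemma~\ref{tools}(a) gives $H\le\sum_l e_{N,l}(d_N+1)^l=o(H)$. This contradiction completes Step~1.

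It follows that $h_A(j)=h_Z(j)$ for $j\le\delta p$, with some fixed $\delta>0$. By Lemma~\ref{tools}(b),
\begin{equation} \label{many}
|A|\gg p^k\deg Z.
\end{equation}

\emph{Step 2: the degree of $Z$ is bounded.}
Suppose not. The polynomials of bounded degree which vanish on $Z$ form a prime ideal over $L$. Its dimension exceeds $k$, since otherwise $Z$ would be a component of a bounded algebraic set. So for each fixed $s$ there are $B\ge s^{k+1}/(k+1)!$ polynomials $b_1,\dots,b_B$ over $\F_p$ of degree at most $s$ which are linearly independent on $Z$.

Put $M:=\lambda s$, where $\lambda$ is a large fixed integer and $s$ is fixed and large in terms of $\lambda$. Choose $j=o(p)$ with $d=o(j)$. Parts (a) and (b) of Lemma~\ref{tools} show that $h_Z(2j)/h_Z(j)$ is bounded in terms of $N$. Hence $Bh_Z(j)>M^kh_Z(2j)$. So there are polynomials $\psi_1,\dots,\psi_B$ of degree at most $j$, not all zero on $Z$, such that
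\[
\sum_\mu b_\mu\,\xi^\alpha\psi_\mu=0\quad\text{on $Z$}\qquad(|\alpha|<M).
\]
Put $\Xi:=\sum_\mu\psi_\mu b_\mu^p$. Derivations kill $b_\mu^p$, and $b_\mu^p$ agrees with $b_\mu$ on $A$. Thus $\Xi|_Z$ vanishes to order at least $M$ at every point of $A$. If $\Xi$ did not vanish on $Z$, then Lemma~\ref{tools}(d) would give $\lambda s|A|\le(s+1)p^k\deg Z$. This contradicts \eqref{many} when $\lambda$ is large.

So there is a nontrivial relation $\sum\psi_\mu b_\mu^p=0$ on $Z$ whose coefficients have degree $o(p)$. Take such a relation with as few nonzero terms as possible, and say $\psi_1\ne 0$. Applying $\psi_1\xi_i-\xi_i(\psi_1)$ gives a shorter relation, which must be trivial. Hence each $\psi_\mu/\psi_1$ is killed by all the $\xi_i$, and so is a $p$-th power in $\F_p(Z)$. These ratios are not all constant, because the $b_\mu$ are independent. Say $\psi_2/\psi_1=\rho^p$ with $\rho$ nonconstant.

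By Lemma~\ref{tools}(d), $\psi_1$ vanishes at $o(p^k\deg Z)$ points of $A$. At any other point $P'$ of $A$, the function $\rho$ is regular and takes some value $t\in\F_p$, and then $\psi_2-t\psi_1=\psi_1(\rho-t)^p$ vanishes to order at least $p$ at $P'$. By Lemma~\ref{tools}(d) again, each $t$ accounts for $o(p^{k-1}\deg Z)$ points. Altogether $|A|=o(p^k\deg Z)$, contrary to \eqref{many}. This completes Step~2, and the theorem follows from \eqref{many}.
\end{proof}


\section{Proof of Theorem~\ref{main}} \label{secmain}

Let $\zeta$ be a primitive $p$-th root of unity. For a function $c$ on $\F_p^N$, put $\hat c(\chi):=\sum_P c(P)\zeta^{\chi(P)}$, where $\chi$ runs over the linear forms on $\F_p^N$. If $c$ takes values in $\Z_p$, define its \emph{depth} to be
\[
v(c):=\min_\chi v(\hat c(\chi)),
\]
where the valuation on $\Z_p[\zeta]$ is normalized by $v(p)=1$. The depth is unaffected by affine changes of coordinates.

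Let $\omega\colon\F_p\to\Z_p$ be the Teichm\"uller lift, which we apply to points coordinatewise. By Stickelberger's theorem, $\sum_x\omega(x)\zeta^{x}$ has valuation $(p-2)/(p-1)$. So $\omega$ is a linear combination of additive characters whose coefficients have valuation at least $-1/(p-1)$. It follows that
\begin{equation} \label{cost}
v\bigl(c\cdot(\Phi\circ\omega)\bigr)\ge v(c)-\frac{\deg\Phi}{p-1}\qquad\text{for all }\Phi\in\Z_p[X_1,\dots,X_N].
\end{equation}

We will bound the depth of a function which is concentrated on a variety. We first need a lemma on divided powers. Let $Q=\sum_{i=1}^k c_iu_i^2$ with $c_i\in\Z_p^*$. In $\Z_p[u_1,\dots,u_k]/(u_1^p,\dots,u_k^p)$ the element $Q^j$ is divisible by $j!$. Write $Q^{(j)}$ for the image of $Q^j/j!$ in $R:=\F_p[u_1,\dots,u_k]/(u_1^p,\dots,u_k^p)$.

\begin{lemma} \label{sltwo}
Put $m:=k(p-1)/2$. Then $R$ is spanned by the elements $u^eQ^{(j)}$ with $|e|+j\le m$.
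\end{lemma}

\begin{proof}
The operators $c_iu_i^2$ and $-(4c_i)^{-1}\partial_i^2$ generate a copy of $\mathfrak{sl}_2$ acting on $\F_p[u_i]/(u_i^p)$. The even and odd parts are the symmetric powers of degrees $(p-1)/2$ and $(p-3)/2$ of the standard representation. Taking the tensor product over $i$ makes $R$ a representation of the algebraic group $\mathrm{SL}_2$. Its weight-$j$ space is the homogeneous part $R_{m+j}$, and the upper unipotent element $x(t)$ acts as multiplication by $\sum_j t^jQ^{(j)}$.

Let $y(t)$ be the lower unipotent element. The Weyl element $\sigma=x(1)y(-1)x(1)$ maps $R_{m-j}$ onto $R_{m+j}$. For $j\ge 0$ and $r\in R_{m-j}$, compare the components of weight $j$ in the identity $\sigma x(-1)r=x(1)y(-1)r$. This gives
\[
\sigma r=\sum_{b\ge 0}Q^{(j+b)}r_b\qquad\text{with }r_b\in R_{m-j-2b}.
\]
So the lemma holds in degrees at least $m$, and it is trivial in lower degrees.
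\end{proof}

Call a variety $Y\subseteq\A^N$ \emph{curved} if some affine-linear function restricts on $Y$ to a function with a nondegenerate critical point at a smooth point of $Y$. A single point counts as curved.

\begin{prop} \label{depth}
Let $Y\subseteq\A^N$ be a bounded irreducible curved variety of dimension $k$. Suppose that $c\colon\F_p^N\to\Z_p$ is divisible by $p^{k+1}$ outside $Y$, and is a unit at $\gg p^k$ points. Then $v(c)\le k/2+o(1)$.
\end{prop}

\begin{proof}
The case $k=0$ is clear. So let $k\ge 1$, and suppose that $v(c)\ge k/2+\epsilon$ for some fixed $\epsilon\in(0,1/2)$.

By Lang--Weil, the point and the function in the definition of curvedness may be taken over $\F_p$. So we can choose affine coordinates $x=(u_1,\dots,u_k,w_1,\dots,w_{N-k})$ such that the origin is a smooth point of $Y$ with tangent space $w=0$, and such that $w_1=Q(u)+O(u^3)$ on $Y$, with $Q$ as in Lemma~\ref{sltwo}. Give the $u_i$ weight $1$ and the $w_i$ weight $2$. The ideal of $Y$ contains a polynomial of bounded degree whose linear part is $w_1$. We lift it to a polynomial $g$ over $\Z_p$ of the form
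\[
g=w_1-Q(u)+(\text{terms of weight at least }3).
\]
Let $\Theta\in\F_p[Y]$ be the reduction of the polynomial $\bigl(g(x^p)-g(x)^p\bigr)/p$, where $x^p$ is taken coordinatewise. Let $\cA_{j,s}\subseteq\F_p[Y]$ be the span of the elements
\[
x^e\,x^{pb}\,\Theta^r\qquad\text{with }|e|+pr\le j\text{ and }|b|\le s,
\]
and put $m:=k(p-1)/2$. We establish three properties of these spaces.

\emph{Orthogonality.} For $P\in Y(\F_p)$, the value $\Theta(P)$ is the reduction of $g(\omega(P))/p$. Suppose that $|e|+pr\le m+3\epsilon p/4$, so that $r\le k$. By \eqref{cost}, the sum
\[
\sum_{P\in\F_p^N}c(P)\,\omega(P)^e\bigl(g(\omega(P))/p\bigr)^r
\]
has valuation at least $v(c)-r-(|e|+r\deg g)/(p-1)$, which is positive. The terms with $P\notin Y$ are divisible by $p$. Writing $\bar c$ for the reduction of $c$, we conclude that
\begin{equation} \label{orth}
\sum_{P\in Y(\F_p)}\bar c(P)\,a(P)=0\qquad\text{for all }a\in\cA_{m+3\epsilon p/4,\,0}.
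\end{equation}

\emph{Generation.} Expand $\Theta$ at the origin of $Y$ as a power series in $u$. It has no terms of degree less than $2p$, and its part of degree $2p$ is the reduction of $\bigl(Q(u)^p-Q(u^p)\bigr)/p$. The image of this part in $R$ is $(p-1)!\,Q^{(p)}$. So if $j=i+pr$ with $0\le i,r<p$, then the image of $w_1^i\Theta^r$ in $R$ is a nonzero constant times $Q^{(j)}$, plus terms of higher degree. By Lemma~\ref{sltwo}, $\cA_{m,0}$ surjects onto $R$.

The local ring $\mathcal O$ of $Y$ at the origin is free of rank $p^k$ over $\mathcal O^p$, and $R$ is the closed fiber of this module. By Nakayama's lemma, $\cA_{m,0}$ contains $p^k$ elements $a_i$ which are linearly independent over $\F_p(Y)^p$. They have degree at most $C_0p$ for a fixed integer $C_0$.

\emph{Differentiation.} Choose a nonzero $J\in\F_p[Y]$ of bounded degree such that the derivations $\xi_i:=J\,\partial/\partial u_i$ send each coordinate to a polynomial of bounded degree. Since $g$ vanishes on $Y$, we have
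\[
\xi_i\Theta=\sum_l x_l^{p-1}\,(\xi_ix_l)\,(\partial g/\partial x_l)^p.
\]
Therefore $\xi_i\cA_{j,s}\subseteq\cA_{j+O(1),\,s+O(1)}$. Also, each element of $\cA_{j,s}$ agrees on $Y(\F_p)$ with an element of $\cA_{j+s,0}$.

Now let $A$ be the set of points of $Y(\F_p)$ at which $\bar cJ\ne 0$, so that $|A|\gg p^k$. Let $\cB\subseteq\F_p^A$ be the space of restrictions of $\cA_{m+\epsilon p/3,\,0}$, and let $\kappa$ be its codimension. By \eqref{orth}, the function $\bar cJ\Phi$ is orthogonal to $\cB$ whenever $\deg\Phi\le\epsilon p/3$. Hence $\kappa\ge h_A(\epsilon p/3)$. By Lemma~\ref{tools}(d) we have $h_A(\delta p)=h_Y(\delta p)$ for a small fixed $\delta>0$. Thus
\begin{equation} \label{kappa}
\kappa\gg p^k.
\end{equation}

We will contradict this. Fix a large integer $s$. Let $\cN$ be the space of sums $\sum a_ib_i^p$ in which the $b_i\in\F_p[Y]$ have degree at most $s$. It has dimension $p^kh_Y(s)$. It lies in the space of elements of $\F_p[Y]$ of degree at most $(s+C_0)p$, where its codimension is
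\[
h_Y\bigl((s+C_0)p\bigr)-p^kh_Y(s)=O(s^{k-1}p^k).
\]
The implied constant does not depend on $s$.

Choose a space $U$ of polynomials of degree at most $Np$ which restricts isomorphically onto $\F_p^A$. Put $z_i:=u_i^p-u_i$. Let $\cW$ be the space of sums $\phi=\sum z^\alpha\phi_\alpha$ over $|\alpha|\le s-N$, with $\phi_\alpha\in U$. These have degree at most $sp$. The $z_i$ vanish on $A$, and $\xi_iz_l=-J\delta_{il}$. So if $\phi_\alpha=0$ for all $|\alpha|<t$, then
\begin{equation} \label{lead}
\xi^\alpha\phi=(-J)^t\,\alpha!\,\phi_\alpha\quad\text{on $A$}\qquad(|\alpha|=t).
\end{equation}
In particular $\dim\cW=\Lambda|A|$, where $\Lambda:=\binom{s-N+k}{k}$.

If $\phi$ also lies in $\cN\subseteq\cA_{m,s}$, then the left side of \eqref{lead} restricts to an element of $\cB$, by the differentiation property. So $\phi_\alpha|_A\in J^{-t}\cB$ for $|\alpha|=t$. Filtering $\cW\cap\cN$ by $t$, we obtain
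\[
\Lambda(|A|-\kappa)\ge\dim(\cW\cap\cN)\ge\Lambda|A|-O(s^{k-1}p^k).
\]
Hence $\kappa=O(p^k/s)$, which contradicts \eqref{kappa} when $s$ is large.
\end{proof}

We now turn to planar functions. Let $D\subseteq\F_p^{2n}$ be the graph of a planar function $f$, and write $\hat D$ for the Fourier transform of its indicator function $1_D$. Planarity says that each vector $(h,y)$ with $h\ne 0$ is a difference of two points of $D$ in exactly one way. In particular the nonzero differences are distinct, so $D$ has at most $p^{l/2}+1$ points in any $l$-dimensional affine subspace.

Let $\Omega$ be the set of linear forms $\chi(x,y)=b\cdot x+a\cdot y$ with $a\ne 0$. We have $\hat D(0)=q$, and $\hat D(\chi)=0$ for all other $\chi\notin\Omega$, and $|\hat D(\chi)|^2=q$ for $\chi\in\Omega$. Let $\eta$ be the quadratic character of $\F_p$ and let $\gamma$ be its Gauss sum. Since $\Z[\zeta]$ has only one prime above $p$, Kronecker's theorem shows that $\hat D(\chi)/\gamma^n$ is a root of unity for $\chi\in\Omega$; see \cite{KSW}. Applying the Galois group, we obtain functions $\eps\colon\Omega\to\{\pm1\}$ and $f^*\colon\Omega\to\F_p$ such that
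\begin{equation} \label{dual}
\hat D(t\chi)=\eta(t)^n\,\eps(\chi)\,\gamma^n\,\zeta^{tf^*(\chi)}\qquad(\chi\in\Omega,\ t\in\F_p^*).
\end{equation}
In particular $v(1_D)=n/2$.

\begin{lemma} \label{piece}
Let $D$ and $D'$ be graphs of planar functions on $\F_p^n$. Let $c$ be $1_D$ or $1_D-1_{D'}$, and let $A$ be its support. If $\Psi_0$ has degree $o(p)$ and $A_{\Psi_0}$ is nonempty, then some bounded irreducible variety of dimension $n$ contains $\gg q$ points of $A_{\Psi_0}$.
\end{lemma}

\begin{proof}
Put $N=2n$. By the form of Theorem~\ref{isolate} proved in Section~\ref{secisolate}, there are a multiple $\Psi$ of $\Psi_0$ of degree $o(p)$, and a bounded irreducible variety $Y$ of some dimension $k$, such that $A_\Psi\subseteq Y$ and $|A_\Psi|\gg p^k$. Since $|A|\le 2q$, we have $k\le n$.

We claim that $Y$ is curved. Let $Y'$ be the variety of pairs $(P,H)$, where $P$ is a smooth point of $Y$ and $H$ is a hyperplane containing the tangent space at $P$. It is irreducible of dimension $N-1$. The kernel of the differential of $(P,H)\mapsto H$ is the kernel of the Hessian at $P$ of the equation of $H$.

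Suppose that $Y$ is not curved. Since $L$ has characteristic $0$, the image of this map then has dimension $N-1-l$ for some $l\ge 1$. By the biduality theorem \cite{Kl}, its general fibers are open subsets of $l$-dimensional affine subspaces. There are $\gg p^{N-1}$ rational pairs $(P,H)$ with $P\in A_\Psi$, and only $O(p^{N-2})$ of them lie in non-general fibers. Hence some $l$-dimensional affine subspace contains $\gg p^l$ points of $D\cup D'$. This is impossible, so the claim holds.

Lift $\Psi$ to a polynomial over $\Z_p$ of the same degree, and put $c':=c\cdot(\Psi\circ\omega)^{N+1}$. Then $c'$ is a unit on $A_\Psi$ and is divisible by $p^{N+1}$ elsewhere. By \eqref{cost} we have $v(c')\ge n/2-o(1)$. Proposition~\ref{depth} now gives $k\ge n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We must show that $D$ lies in a bounded algebraic set of dimension $n$. Consider the bounded irreducible $n$-dimensional varieties which contain $\gg q$ points of $D$. Any two of them share $o(q)$ rational points, so there are at most countably many of them. Call them $Y_1,Y_2,\dots$.

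Suppose that no finite union of the $Y_i$ contains $D$. Then for each fixed $s$, some polynomial of bounded degree vanishes on all $Y_i$ with $i\le s$ but does not vanish identically on $D$. Letting $s$ tend to infinity sufficiently slowly, we obtain a polynomial $\Psi_0$ of degree $o(p)$ which vanishes on every $Y_i$ and for which $D_{\Psi_0}$ is nonempty. By Lemma~\ref{piece}, some $Y_i$ meets $D_{\Psi_0}$. This is a contradiction.
\end{proof}


\section{Proof of Theorem~\ref{count}} \label{seccount}

Part (1) follows at once from Lemma~\ref{piece}, applied with $c=1_D-1_{D'}$ and $\Psi_0=1$. For part (2), note that there are only $p^{O(1)}$ choices for the algebraic set in Theorem~\ref{main}. So it suffices to show that a bounded algebraic set $\cY\subseteq\A^{2n}$ of dimension $n$ contains only boundedly many planar graphs.

For a planar graph $D$, put
\[
S(P):=\#\{(P_1,P_2)\in D\times D: P_1+P_2=2P\}-1.
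\]
Since $D$ has distinct differences, we have $|S|\le 1$. By \eqref{dual},
\begin{equation} \label{Shat}
\hat S(\chi)=\gamma^{2n}\zeta^{f^*(\chi)}\quad(\chi\in\Omega),\qquad \hat S(\chi)=0\quad(\chi\notin\Omega).
\end{equation}

We first show that $\cY$ leaves only boundedly many possibilities for most values of $f^*$.

\begin{lemma} \label{phases}
There are a fixed integer $r$, and sets $\cC(\chi)\subseteq\F_p$ of size at most $r$ which depend only on $\cY$ and $\chi$, with the following property. If the graph of a planar function $f$ lies in $\cY$, then $f^*(\chi)\in\cC(\chi)$ for all but $o(q^2)$ forms $\chi\in\Omega$.
\end{lemma}

\begin{proof}
Choose a Whitney stratification over $L$ of the projective closure of $\cY$, such that the part at infinity is a union of strata and the union $X$ of the $n$-dimensional strata is affine. By Bertini's theorem and biduality, all $\chi$ outside some bounded homogeneous hypersurface have the following two properties. The critical points of $\chi$ on the affine strata are finite in number and nondegenerate, and their critical values are distinct. Inside the hyperplane at infinity, the hyperplane $\chi=0$ is transversal to all strata. Call such $\chi$ \emph{good}. For good $\chi$, let $\cC(\chi)$ be the set of critical values in $\F_p$ of $\chi$ on $X$, and let $\cC'(\chi)$ be the corresponding set for the other affine strata. For the remaining $\chi$, let $\cC(\chi)$ be empty.

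Put
\[
\alpha(\chi,c):=\frac{1}{p-1}\sum_{t\in\F_p^*}\eta(t)^n\zeta^{-tc}\,\widehat{1_X}(t\chi).
\]
We claim that, uniformly for good $\chi$,
\begin{equation} \label{amp}
|\alpha(\chi,c)|\le
\begin{cases}
(1+o(1))\sqrt q&\text{if }c\in\cC(\chi),\\
o(\sqrt q)&\text{if }c\notin\cC(\chi)\cup\cC'(\chi).
\end{cases}
\end{equation}

Consider the complex $\mathcal M:=R(\chi|_X)_!\overline{\mathbb Q}_\ell[n]$ on $\A^1$. In characteristic $0$ we compute its vanishing cycles by compactifying $\chi$ to a pencil of hyperplane sections; see \cite[Ch.~4--6]{Di}. The extension by zero of $\overline{\mathbb Q}_\ell[n]$ from $X$ to $\cY$ is perverse. By transversality at infinity, the vanishing cycles of $\mathcal M$ are the direct sum of the local vanishing cycles of this perverse sheaf at the critical points. So they are concentrated in perverse degree $0$, they occur only at critical values, and they have dimension $1$ at a critical value on $X$. In particular, the perverse cohomology sheaves of $\mathcal M$ in nonzero degrees are lisse on $\A^1$, and hence geometrically constant. After enlarging the excluded hypersurface, generic base change and generic tameness \cite{De1,Ka} show that the same statements hold in characteristic $p$, and that all the sheaves involved are tame of bounded conductor.

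Thus $\#\{P\in X(\F_p):\chi(P)=s\}$ is the sum of a constant and, up to sign, the trace functions at $s$ of boundedly many simple perverse sheaves of weight at most $n$. Now $(p-1)\alpha(\chi,c)$ is the sum over $s$ of this count multiplied by $\gamma\,\eta(s-c)$ if $n$ is odd, and by $p\delta_{s,c}-1$ if $n$ is even. Constants contribute nothing to this sum.

Let $\mathcal K_c$ be the Kummer sheaf of $\eta(s-c)$ if $n$ is odd, and the skyscraper sheaf at $c$ if $n$ is even. By Deligne's theorem \cite{De2}, a constituent contributes at most $(1+o(1))\sqrt q$ to $|\alpha|$ if it is geometrically isomorphic to $\mathcal K_c$, and contributes $O(\sqrt{q/p})$ otherwise. Since $\mathcal K_c$ has a one-dimensional space of vanishing cycles at $c$, and the vanishing cycle functor is exact, the multiplicity of $\mathcal K_c$ is at most the dimension of the vanishing cycles of $\mathcal M$ at $c$. This proves \eqref{amp}.

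Next we show that $f^*(\chi)\in\cC'(\chi)$ for only $o(q^2)$ good $\chi$. For such a $\chi$, the critical point $P$ with value $f^*(\chi)$ is unique, and hence rational. It lies on a stratum of dimension $l<n$, and $\chi$ lies in the conormal space $W$ of this stratum at $P$, which has $p^{2n-l}$ elements. By \eqref{Shat},
\[
q\,\Bigl|\sum_{\chi\in W\cap\Omega}\zeta^{f^*(\chi)-\chi(P)}\Bigr|=|W|\,\Bigl|\sum_{P'\in P+W^\perp}S(P')\Bigr|\le q^2.
\]
Since $f^*(t\chi)=tf^*(\chi)$, it follows that at most $|W|/p+q$ forms $\chi\in W\cap\Omega$ satisfy $f^*(\chi)=\chi(P)$. Summing over $P$ gives $O(q^2/p)$, as required.

Finally, $D\subseteq\cY$ implies that
\[
q-o(q)=|D\cap X|=\frac1{q^2}\sum_\chi\overline{\hat D(\chi)}\,\widehat{1_X}(\chi).
\]
The forms outside $\Omega$ contribute $O(1)$. By Cauchy--Schwarz and Parseval, any set of $o(q^2)$ forms in $\Omega$ contributes $o(q)$. So we may restrict the sum to good $\chi\in\Omega$ with $f^*(\chi)\notin\cC'(\chi)$. This set is stable under $\F_p^*$, so by \eqref{dual} we may replace each summand by its average $\eps(\chi)\overline{\gamma}^{\,n}\alpha(\chi,f^*(\chi))$ over $\F_p^*$. Now \eqref{amp} shows that $f^*(\chi)\in\cC(\chi)$ for at least $(1-o(1))q^2$ forms $\chi$.
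\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}(2)]
Suppose that $\cY$ contains distinct planar graphs $D_1,\dots,D_M$, where $M$ is fixed and large. Let $f_i^*$, $\eps_i$ and $S_i$ be the associated functions. Give each point of $\cY(\F_p)$ measure $1/q$, so that the total measure $\mu$ is bounded and the functions $u_i:=1_{D_i}$ have norm $1$. Write $\E$ for the average over $\chi\in\Omega$. By Parseval's identity and \eqref{dual},
\[
\langle u_i,u_j\rangle=\E\,\eps_i\eps_j1_{f_i^*=f_j^*}+o(1).
\]

Let $T_l$ be the integral operator on $L^2(\cY(\F_p))$ with kernel
\[
K_l(P,P'):=\frac1p\sum_{t\ne 0,1}\eta\bigl(t(1-t)\bigr)^n\,S_l\bigl(tP+(1-t)P'\bigr).
\]
Note that $|K_l|\le 1$. For $t\ne 0,1$, equations \eqref{dual} and \eqref{Shat} give
\[
\sum_{P\in D_i,\ P'\in D_j}S_l\bigl(tP+(1-t)P'\bigr)=\eta\bigl(t(1-t)\bigr)^n\sum_{\chi\in\Omega}\eps_i\eps_j\,\zeta^{tf_i^*+(1-t)f_j^*-f_l^*}.
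\]
Averaging over $t$, and then over the scalar multiples of $\chi$, we find that
\[
\langle T_lu_i,u_j\rangle=\E\,\eps_i\eps_j1_{f_i^*=f_j^*=f_l^*}+o(1).
\]

Let $T$ be the average of $T_1,\dots,T_M$. Let $\rho_\chi(c)$ be the proportion of indices $l$ with $f_l^*(\chi)=c$, and put
\[
\Delta_{ij}(\chi,c):=\bigl(\eps_i(\chi)1_{f_i^*(\chi)=c}-\eps_j(\chi)1_{f_j^*(\chi)=c}\bigr)^2.
\]
Then $\sum_c\Delta_{ij}(\chi,c)\le 4$, and
\begin{align*}
\|u_i-u_j\|^2&=\E\sum_c\Delta_{ij}(\chi,c)+o(1),\\
\langle T(u_i-u_j),u_i-u_j\rangle&=\E\sum_c\rho_\chi(c)\,\Delta_{ij}(\chi,c)+o(1).
\end{align*}

Fix a small $\theta>0$. Let $\beta_i$ be the proportion of $\chi\in\Omega$ for which $\rho_\chi(f_i^*(\chi))<\theta$. By Lemma~\ref{phases}, the average of the $\beta_i$ is at most $r\theta+o(1)$. So at least half of the indices satisfy $\beta_i\le 3r\theta$.

The Hilbert--Schmidt norm of $T$ is at most $\mu$, regardless of $M$. Hence $T$ is within $\theta^2/8$, in operator norm, of an operator whose rank and norm are bounded in terms of $\mu$ and $\theta$. If $M$ is large in terms of $\mu$ and $\theta$, then the pigeonhole principle gives $i\ne j$ with $\beta_i,\beta_j\le 3r\theta$ and $\langle T(u_i-u_j),u_i-u_j\rangle\le\theta^2$. For these indices,
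\[
\|u_i-u_j\|^2\le\theta^{-1}\cdot\theta^2+4(\beta_i+\beta_j)+o(1)\le(1+24r)\theta+o(1).
\]
When $\theta$ is small, this contradicts part (1).
\end{proof}


\section{Remarks on the Dembowski--Ostrom conjecture} \label{secremarks}

The proof of Theorem~\ref{main} uses only three facts about the graph $D$: it has $q$ points, its Fourier transform is divisible by $p^{n/2}$, and it has few points on every affine subspace. The last of these cannot be dropped. For any permutation $\pi$ of $\F_p$, the graph of the bent function $(x_1,x_2)\mapsto x_1\pi(x_2)$ has $p^2$ points and Fourier transform divisible by $p$. But it is a union of lines, and for most $\pi$ it lies on no surface of bounded degree. So the bounded degree in Theorem~\ref{main} is a property of planar functions which bent functions do not share.

It is also essential that we work over the prime field. The analogue of Theorem~\ref{isolate} over $\F_{p^2}$, with $p^2$ in place of $p$, is false. For if $A$ is the set of $p^3$ affine points of a Hermitian curve, then by B\'ezout's theorem every polynomial of degree at most $p^2/2$ is either zero on $A$ or nonzero at $\gg p^3$ of its points.

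For fixed $n$ and large $p$, Theorem~\ref{main} reduces the Dembowski--Ostrom conjecture to a question about finitely many algebraic families of varieties, and Lemma~\ref{phases} identifies the dual function $f^*$ generically with a branch of their projective duals. It remains to show that these varieties are graphs of quadratic maps. We have not been able to do this. In particular, we cannot rule out that the dual branch is multivalued over $\overline{\F}_p$ while having just one rational value at each rational point, as happens for exceptional covers.

Finally, our constants depend on $n$, so we learn nothing about a fixed small characteristic. In view of the Coulter--Matthews monomials, whose coordinates have arbitrarily large degree, one should expect that case to be of a different nature.


\end{document}
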